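\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp Markov convexity and nonembeddability of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Carnot group is Markov $p$-convex exactly when $p\ge2\kappa$, where $\kappa$ is the least integer such that $\ad_X^\kappa Y=0$ for all horizontal $X$ and $Y$. The same formula holds for graded groups and for finitely generated groups of polynomial growth. In particular, there are Markov $6$-convex Carnot groups of every step. This disproves one conjecture of Gartland and proves another.

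For $2\le p<2\kappa$, the least distortion of the ball of radius $R$ in a group of polynomial growth into a Markov $p$-convex metric space has order $(\log R)^{1/p-1/(2\kappa)}$. We also show that the distortion of the $n$th Laakso graph into the Heisenberg group has order $n^{1/4}$.
\end{abstract}

\maketitle

\section{Introduction}

The Ribe program looks for metric formulations of the local properties of Banach spaces; see \cite{naor}. Such a formulation makes sense in any metric space, and it can then be used to obstruct embeddings between spaces with no linear structure. We write $c_M(A)$ for the distortion of a metric space $A$ into a metric space $M$, that is, the infimum of $\|f\|_{lip}\|f^{-1}\|_{lip}$ over injections $f:A\to M$.

This paper concerns the metric form of uniform convexity, due to Lee, Naor and Peres \cite{LNP}. Let $\{Z_t\}_{t\in\Z}$ be a Markov chain. Let $\{\tilde Z_t(\tau)\}_{t\in\Z}$ be a copy that agrees with it up to time $\tau$ and moves independently afterwards. For $p>0$ and a map $f$ from the state space to $(M,d)$, put
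\begin{align*}
\cE_k(d)&=2^{-kp}\sum_{t\in\Z}\E\, d\big(f(Z_t),f(\tilde Z_t(t-2^k))\big)^p,\\
\cE(d)&=\sum_{t\in\Z}\E\, d\big(f(Z_t),f(Z_{t-1})\big)^p.
\end{align*}
Let $\Pi_p(M)$ be the least $\Pi$ such that $\sum_{k\ge0}\cE_k(d)\le\Pi^p\cE(d)$ for all chains and all $f$. The space is \emph{Markov $p$-convex} if $\Pi_p(M)<\infty$. For Banach spaces this is equivalent to having an equivalent $p$-convex norm \cite{LNP,MN}. Directly from the definition,
\begin{equation}\label{obstruction}
\Pi_p(A)\le c_M(A)\,\Pi_p(M).
\end{equation}

By a \emph{graded group} we mean a simply connected Lie group with Lie algebra $\g=V_1\oplus\dots\oplus V_s$, where $[V_i,V_j]\subset V_{i+j}$, $V_i=0$ for $i>s$, and $V_1,V_s\neq0$. It carries a left-invariant homogeneous metric, unique up to biLipschitz equivalence. It is a \emph{Carnot group} of step $s$ if $V_1$ generates $\g$.

Li proved that every graded group is Markov $p$-convex for some $p$ \cite{li-carnot}, and that for the Heisenberg groups the range is exactly $p\ge4$ \cite{li}. Gartland \cite{gartland} showed that $p\ge2s$ always suffices. He also showed that it is necessary when the model filiform group of step $s$ is a graded subquotient, which covers free Carnot groups, jet spaces and all Carnot groups with $s\le3$. He made two conjectures \cite[\S1.2]{gartland}. The first is that no Carnot group of step $s$ is Markov $p$-convex for $p<2s$. The second is that a graded group has the same range of $p$ as its largest Carnot subgroup.

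The answer turns out to depend on an Engel-type condition on the first layer. Define
\[
\kappa(G)=\min\{k\ge1:\ \ad_X^kY=0\text{ for all }X,Y\in V_1\}.
\]
An infinite finitely generated group of polynomial growth has a Carnot group as its asymptotic cone \cite{gromov,pansu}, and we define its $\kappa$ to be that of the cone.

\begin{theorem}\label{main}
Let $G$ be a graded group, or an infinite finitely generated group of polynomial growth with a word metric. Then $G$ is Markov $p$-convex if and only if $p\ge2\kappa(G)$.
\end{theorem}

Since $\kappa$ depends only on the subalgebra generated by $V_1$, this proves Gartland's second conjecture (with the necessary proviso $V_1\ne0$). The first conjecture fails in every step beyond those in which he proved it.

\begin{corollary}\label{examples}
For $s\ge3$, the least exponents of Markov convexity of Carnot groups of step $s$ are exactly the numbers $6,8,\dots,2s$.
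\end{corollary}

We also find the rate at which Markov convexity fails below the critical exponent. Let $B_\Gamma(R)$ be the ball of radius $R$ about the identity in $\Gamma$. Logarithms are to base $2$.

\begin{theorem}\label{balls}
Let $\Gamma$ be an infinite finitely generated group of polynomial growth, let $p\ge2$, and put $\alpha=\max\{\frac1p-\frac1{2\kappa(\Gamma)},0\}$. Then, with constants independent of $R\ge2$,
\[
\Pi_p(B_\Gamma(R))\asymp(\log R)^\alpha.
\]
\end{theorem}

\begin{corollary}\label{nonembedding}
With the same notation, every Markov $p$-convex metric space $M$ satisfies $c_M(B_\Gamma(R))\gtrsim(\log R)^\alpha/\Pi_p(M)$. There is a Markov $p$-convex metric space $M$ with $c_M(B_\Gamma(R))\lesssim(\log R)^\alpha$ for all $R\ge2$.
\end{corollary}

The lower bounds were known up to powers of $\log\log R$ for the discrete Heisenberg group \cite[Corollary 1.4]{li} and for lattices in Gartland's class of groups \cite{gartland}. Uniformly convex Banach targets obey stronger bounds \cite{lafforgue-naor,ryoo}. Corollary \ref{nonembedding} shows that those bounds do not extend to Markov convex metric targets.

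The lower bound in \cite{li} comes from embedding Laakso graphs $\cL_n$, recalled in Section \ref{s:laakso}, into the three-dimensional Heisenberg group $\HH_1$ with distortion $O(n^{1/4}\sqrt{\log n})$. We remove the logarithm.

\begin{theorem}\label{laakso}
$c_{\HH_1}(\cL_n)\asymp n^{1/4}$.
\end{theorem}

We do not determine the distortion of $\cL_n$ into groups of higher step.

The upper bounds in \cite{li,gartland} follow \cite{MN} in deducing Markov convexity from a four-point inequality. We instead compare each path with the horizontal line extrapolated from its past. In a frame moving along a line of direction $X$, a horizontal error $v$ becomes $e^{-\tau\ad_X}v$, which lies in the first $\kappa$ layers. An error of relative size $\theta$ therefore moves the endpoint by a relative distance $O(\theta^{1/\kappa})$, whatever the step. A square function estimate shows that $\theta^2$ is summable over scales, and this gives the exponent $2\kappa$.

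For the lower bound we add a random slope at each scale and control the speed by Khintchine's inequality, an idea used by Gartland in jet spaces. Our paths are not required to meet again after they separate, which lets the argument run in every group.

\subsection{Preliminaries}
We treat two cases together. In both, $G$ is a simply connected nilpotent Lie group, identified with its Lie algebra $\g=V_1\oplus\dots\oplus V_s$ by the exponential map. Thus $x^{-1}=-x$.
\begin{itemize}
\item[(G)] $G$ is graded, $\Gamma=G$, and $d$ is a homogeneous metric.
\item[(L)] $\Gamma$ is a lattice in $G\ne\{0\}$ and $d$ is a word metric. Here $V_i$ is a complement of $\g^{i+1}$ in $\g^i$, where $\{\g^i\}$ is the lower central series.
\end{itemize}
Implicit constants may depend on these data and on $p$.

Give each $V_i$ a Euclidean norm. For $x=\sum x_i$ with $x_i\in V_i$, set
\[
|x|=\sum|x_i|,\qquad N(x)=\max|x_i|^{1/i},\qquad \delta_\rho x=\sum\rho^ix_i,\qquad\pi(x)=x_1.
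\]
Then $\pi$ is a homomorphism, $N(x+y)\le N(x)+N(y)$, and
\begin{equation}\label{ballbox}
d(x,y)\asymp N(x^{-1}y),\qquad x,y\in\Gamma.
\end{equation}
In case (G) this follows from homogeneity. In case (L) it is Guivarc'h's estimate \cite{guivarch} (see also \cite{breuillard}), whose additive constant is absorbed because $\Gamma$ is discrete. Lattices in $G$ are cocompact, so we may fix a map $G\ni x\mapsto\lfloor x\rfloor\in\Gamma$ that is the identity on $\Gamma$ and satisfies $N(x^{-1}\lfloor x\rfloor)\lesssim1$. We put $d_\pi(x,y)=|\pi(x)-\pi(y)|$, so that $d_\pi\lesssim d$.

Let $[x,y]_\rho=\delta_{1/\rho}[\delta_\rho x,\delta_\rho y]$, where $\rho>0$ in case (G) and $\rho\ge1$ in case (L). Since $[V_i,V_j]\subset\bigoplus_{l\ge i+j}V_l$, these brackets converge to a graded bracket $[\cdot,\cdot]_\infty$, and
\[
|[x,y]_\rho-[x,y]_\infty|\lesssim\eta(\rho)|x||y|,
\]
where $\eta=0$ in case (G) and $\eta(\rho)=1/\rho$ in case (L). In case (L) the limit bracket defines the asymptotic cone. From now on $\ad$ and $\kappa$ refer to $[\cdot,\cdot]_\infty$.

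For $a=(a_1,\dots,a_m)\in\g^m$, let $\|a\|_1=\sum|a_i|$, and let $P_\rho(a)$ be the product of the $a_i$ in the group with bracket $[\cdot,\cdot]_\rho$. Thus $\delta_{1/\rho}(a_1\cdots a_m)=P_\rho(\delta_{1/\rho}a_1,\dots,\delta_{1/\rho}a_m)$.

\begin{lemma}\label{products}
If $a,b\in\g^m$ and $\|a\|_1,\|b\|_1\le A$, then
\[
|P_\rho(a)-P_\infty(b)|\lesssim\|a-b\|_1+\eta(\rho),\qquad\Big|P_\infty(a)-\sum a_i\Big|\lesssim\|a\|_1^2.
\]
The constants depend on $A$ but not on $m$ or $\rho$.
\end{lemma}

\begin{proof}
Every word has coefficient in $[0,1]$ in the formal series $e^{a_1}\cdots e^{a_m}$. A word of length $q$ can be cut into nonempty pieces in $2^{q-1}$ ways, so its coefficient $c_{i_1\dots i_q}$ in the logarithm of this series has modulus at most $2^{q-1}$. Dynkin's formula gives
\[
P_\rho(a)=\sum_ia_i+\sum_{q=2}^s\frac1q\sum_{i_1,\dots,i_q}c_{i_1\dots i_q}[a_{i_1},[\dots,[a_{i_{q-1}},a_{i_q}]_\rho\dots]_\rho]_\rho.
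\]
Both estimates follow by multilinearity.
\end{proof}

Rescaling by $\rho=N(x)+N(y)+1$, we obtain in particular
\begin{equation}\label{quasi}
N(xy)\lesssim N(x)+N(y)+1,\qquad x,y\in G.
\end{equation}

\section{Markov convexity and nonembeddability of nilpotent groups}

\subsection{Upper bound}
In this subsection $p\ge2$, $\alpha=\max\{\frac1p-\frac1{2\kappa},0\}$, and $L=2^k$. Intervals are intervals of integers. For $0\le j\le k$, let $\cD_j$ be the partition of $\{1,\dots,L\}$ into $2^j$ intervals of equal length. For $w\in\g^L$, write $w(J)=\sum_{i\in J}w_i$ and define the norm
\[
\|w\|_*=\max_{0\le j\le k}2^{j/4}\Big(\sum_{J\in\cD_j}|w(J)|^2\Big)^{1/2}.
\]
This norm discounts rapid oscillation, but it still controls products. The next lemma is a discrete form of the estimate behind Young integration \cite{young}.

\begin{lemma}\label{young}
There is $\eps>0$, independent of $L$, such that $\|w\|_*\le\eps$ implies $|P_\infty(w)|\le1$.
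\end{lemma}

\begin{proof}
Take $C$ with $|P_\infty(a,b)-a-b|\le C(|a|^2+|b|^2)$ for $|a|,|b|\le1$. Choose $\eps\le\frac12$ with $1+4C\eps\le\sqrt2$. Let $P(J)=P_\infty((w_i)_{i\in J})$ and $r_j=\sum_{J\in\cD_j}|P(J)-w(J)|$. We show by downward induction that $r_j\le\eps2^{-j/2}$, starting from $r_k=0$. If this holds for some $j\ge1$, then $|P(J)|\le2\eps\le1$ for $J\in\cD_j$, and so
\[
r_{j-1}\le r_j+C\sum_{J\in\cD_j}|P(J)|^2\le r_j+2C(\eps^22^{-j/2}+r_j^2)\le(1+4C\eps)\eps2^{-j/2}.
\]
This closes the induction. Finally, $|P_\infty(w)|\le\eps+r_0\le1$.
\end{proof}

The following proposition is where the definition of $\kappa$ enters.

\begin{proposition}\label{line}
Let $z\in V_1$, $X=Lz$ and $v\in V_1^L$. Then
\[
N\big(P_\infty(-X,z,v_1,z,v_2,\dots,z,v_L)\big)\lesssim\|v\|_*^{1/\kappa}\big(|X|+\|v\|_*\big)^{1-1/\kappa}.
\]
\end{proposition}

\begin{proof}
We work in the graded group and assume $v\ne0$. Put $\tau_i=1-i/L$. The product in question equals $w_1\cdots w_L$, where
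\[
w_i=z^{-(L-i)}v_iz^{L-i}=e^{-\tau_i\ad_X}v_i=\sum_{m=0}^{\kappa-1}\frac{(-\tau_i)^m}{m!}\ad_X^mv_i.
\]
An initial segment of $\{1,\dots,L\}$ is a disjoint union of at most one interval from each $\cD_j$. Hence $|v(J)|\lesssim\|v\|_*$ for every interval $J$. The variation of $\tau_i^m$ on $J\in\cD_j$ is at most $m2^{-j}$, so summation by parts gives
\[
\Big|\sum_{i\in J}\tau_i^mv_i\Big|\lesssim|v(J)|+2^{-j}\|v\|_*.
\]
It follows that $\|(\tau_i^mv_i)_i\|_*\lesssim\|v\|_*$. The $V_{m+1}$-component of $w$ therefore has $*$-norm $O(|X|^m\|v\|_*)$ for $m<\kappa$, and it vanishes for $m\ge\kappa$.

Let $A=|X|+\|v\|_*$ and $\lambda=A(\|v\|_*/A)^{1/\kappa}$. For $m<\kappa$ we have $\lambda^{m+1}\ge A^m\|v\|_*$. Thus $\|\delta_{1/(C\lambda)}w\|_*\le\eps$ for a large constant $C$, and Lemma \ref{young} gives $N(w_1\cdots w_L)\le C\lambda$.
\end{proof}

Next we sum the errors over scales, by a weighted estimate in the style of Dorronsoro \cite{dorronsoro}. Let $u:\Z\to V_1$, and let $u_J$ denote its average on $J$. For an interval $I$ of length $2L$, with left half $I^-$ and right half $I^+$, put
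\[
b(I)=\frac1L\big\|(u_i-u_{I^-})_{i\in I^+}\big\|_*,\qquad m(I)=\Big(\frac1{|I|}\sum_{i\in I}|u_i|^2\Big)^{1/2}.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{bm}
b(I)+|u_{I^-}|\lesssim m(I).
\end{equation}

\begin{lemma}\label{square}
Summing over all intervals $I\subset\Z$ of lengths $2,4,8,\dots$, we have
\[
\sum_Ib(I)^2m(I)^{p-2}\lesssim\sum_t|u_t|^p.
\]
\end{lemma}

\begin{proof}
Put $\Delta_J=u_{J^+}-u_{J^-}$, and regard $\cD_j$ as a partition of $I^+$. By orthogonality,
\[
2^{-j}\sum_{J\in\cD_j}|u_J-u_{I^-}|^2=|\Delta_I|^2+\frac14\sum_{i<j}2^{-i}\sum_{J\in\cD_i}|\Delta_J|^2.
\]
Multiplying the left side by $2^{-j/2}$ and maximizing over $j$ gives $b(I)^2$. Hence
\begin{equation}\label{haar}
b(I)^2\lesssim\sum_J(|J|/|I|)^{3/2}|\Delta_J|^2,
\end{equation}
where $J$ runs over $I$ and its dyadic subintervals of length at least $2$.

Fix $K$ and one of the $2^K$ translates of the grid of dyadic intervals of lengths $2,\dots,2^K$. With $I$ and $J$ restricted to this grid, let $S(t)^2=\sum_{J\ni t}|\Delta_J|^2$ and $m^*(t)=\max_{I\ni t}m(I)$. By \eqref{haar},
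\begin{align*}
\sum_I|I|\,b(I)^2m(I)^{p-2}&\lesssim\sum_J|J||\Delta_J|^2\sum_{I\supseteq J}(|J|/|I|)^{1/2}m(I)^{p-2}\\
&\lesssim\sum_tS(t)^2m^*(t)^{p-2}\lesssim\sum_t|u_t|^p.
\end{align*}
The last step uses H\"older's inequality, Burkholder's inequality $\|S\|_p\lesssim\|u\|_p$ for Hilbert space valued martingales \cite{burkholder}, and, if $p>2$, Doob's inequality in $\ell_{p/2}$, which gives $\|m^*\|_p\lesssim\|u\|_p$.

An interval $I$ of one of these lengths belongs to a fraction $1/|I|$ of the grids. Average over the grids and let $K\to\infty$.
\end{proof}

\begin{proposition}\label{upper}
For every Markov chain, every map $f$ into $\Gamma$, and every $K\ge1$,
\[
\sum_{k=0}^{K-1}\cE_k(d)\lesssim K^{p\alpha}\cE(d_\pi)+\cE(d).
\]
\end{proposition}

\begin{proof}
First consider a deterministic sequence $\{x_t\}_{t\in\Z}$ in $\Gamma$. Put $h_t=x_{t-1}^{-1}x_t$, $u_t=\pi(h_t)$ and $d_t=d(x_{t-1},x_t)$. For $I=(t-2L,t]$, set $z=u_{I^-}$, $X=Lz$, and
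\[
D(I)=\frac1L\,d\big(x_t,\,x_{t-L}\lfloor X\rfloor\big),\qquad\mu(I)=\Big(\frac1{|I|}\sum_{i\in I}d_i^2\Big)^{1/2}.
\]
We claim that
\begin{equation}\label{predict}
D(I)\lesssim b(I)^{1/\kappa}m(I)^{1-1/\kappa}+L^{-1/(2s)}\mu(I).
\end{equation}
If $\mu(I)=0$, then $D(I)=0$. Otherwise let $\rho=2L\mu(I)$, so that
\[
\sum_{i\in I}d_i\le\rho,\qquad\sum_{i\in I}(d_i/\rho)^2=\frac1{2L},\qquad|X|\lesssim\rho.
\]
In case (L) some $d_i$ is at least $1$, so $\rho\ge\sqrt L$. In both cases $\eta(\rho)\le L^{-1/2}$.

For $i\in I^+$ let $v_i=u_i-z$. By \eqref{ballbox} and Lemma \ref{products}, both $\delta_{1/\rho}h_i$ and $P_\infty(z/\rho,v_i/\rho)$ differ from $u_i/\rho$ by $O((d_i/\rho)^2+L^{-2})$. Hence the two sequences
\[
\big(-X/\rho,\ (\delta_{1/\rho}h_i)_{i\in I^+}\big),\qquad\big(-X/\rho,\ (P_\infty(z/\rho,v_i/\rho))_{i\in I^+}\big)
\]
have $\ell_1$-norm $O(1)$ and are at $\ell_1$-distance $O(1/L)$. Let $g=X^{-1}x_{t-L}^{-1}x_t$, and let $g'$ be the product in Proposition \ref{line} formed from $z$ and $(v_i)_{i\in I^+}$. Lemma \ref{products} gives $|\delta_{1/\rho}(g-g')|\lesssim L^{-1/2}$. With Proposition \ref{line} and \eqref{bm}, this yields
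\[
N(g)\le N(g')+N(g-g')\lesssim L\,b(I)^{1/\kappa}m(I)^{1-1/\kappa}+\rho L^{-1/(2s)}.
\]
In case (G) we have $LD(I)\lesssim N(g)$. In case (L), \eqref{quasi} gives $LD(I)\lesssim N(g)+1$, and $1\le\rho L^{-1/2}$. This proves \eqref{predict}.

For each $L$, Jensen's inequality gives $\sum_{|I|=2L}\mu(I)^p\le\sum_td_t^p$ and $\sum_{|I|=2L}m(I)^p\le\sum_t|u_t|^p$. If $p\ge2\kappa$, then $(b^{1/\kappa}m^{1-1/\kappa})^p\lesssim b^2m^{p-2}$ by \eqref{bm}. If $p<2\kappa$, we apply H\"older's inequality to the factorization
\[
(b^{1/\kappa}m^{1-1/\kappa})^p=(b^2m^{p-2})^{p/(2\kappa)}(m^p)^{1-p/(2\kappa)}.
\]
In either case, \eqref{predict} and Lemma \ref{square} give
\begin{equation}\label{pathwise}
\sum_{k=0}^{K-1}\ \sum_{|I|=2^{k+1}}D(I)^p\lesssim K^{p\alpha}\sum_t|u_t|^p+\sum_td_t^p.
\end{equation}

Now take $x_i=f(Z_i)$. The sequence $\tilde x_i=f(\tilde Z_i(t-L))$ has the same law and agrees with $x_i$ for $i\le t-L$. The point $x_{t-L}\lfloor X\rfloor$ is therefore the same for both sequences, and so
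\[
L^{-p}\,\E\, d(x_t,\tilde x_t)^p\le2^p\,\E\, D((t-2L,t])^p.
\]
Taking expectations in \eqref{pathwise} finishes the proof.
\end{proof}

\begin{remark}
In case (G) the argument used only that $V_1$ is a Hilbert space, that the bracket is bounded, and that \eqref{ballbox} holds. It therefore also covers infinite-dimensional groups with these properties, including the group $\HH_\infty$ of \cite[Theorem 1.1]{li}.
\end{remark}

\subsection{Lower bound}
Now let $p>0$ be arbitrary. Fix $X,Y\in V_1$ with $|Y|=1$ and $W=\ad_X^{\kappa-1}Y\ne0$.

\begin{lemma}\label{push}
There are $\eps_1,c,L_0>0$ with the following property. Let $L\ge L_0$ be even, let $I\subset\{1,\dots,L\}$ be an interval of length $L/2$, and let $y_1,\dots,y_L\in V_1$ satisfy $\frac1L\sum|y_i-X|\le\eps_1$. If $|\theta|\le\eps_1$ and $y_i'=y_i+\theta\mathbf 1_I(i)Y$, then
\[
N\big((y_1\cdots y_L)^{-1}y_1'\cdots y_L'\big)\ge cL|\theta|^{1/\kappa}.
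\]
\end{lemma}

\begin{proof}
Let $Q(\theta)$ be the $V_\kappa$-component of
\[
P_L(-y_L/L,\dots,-y_1/L,\ y_1'/L,\dots,y_L'/L).
\]
The left side of the desired inequality is at least $L|Q(\theta)|^{1/\kappa}$. Define $Q_0$ in the same way, with $P_\infty$ in place of $P_L$ and with every $y_i$ equal to $X$. Both are polynomials of degree at most $s$ that vanish at $0$. Assume $\eps_1\le1$. By Lemma \ref{products}, on $[-1,1]$ they are $O(1)$ and differ by $O(\eps_1+1/L)$. The same bounds then hold for their coefficients.

If $aL$ indices follow $I$, then $Q_0(\theta)$ is the $V_\kappa$-component of
\[
P_\infty\big(-aX,\ -X/2,\ (X+\theta Y)/2,\ aX\big).
\]
By the formula for the differential of the exponential map, this product has derivative $\int_a^{a+1/2}e^{-\tau\ad_X}Y\,d\tau$ at $\theta=0$. Thus $|Q_0'(0)|\ge2^{-\kappa}|W|/\kappa!$. For $\eps_1$ small and $L_0$ large, we conclude that $|Q(\theta)|\gtrsim|\theta|$ whenever $|\theta|\le\eps_1$.
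\end{proof}

\begin{proposition}\label{lower}
For all large $n$, $\Pi_p(B_\Gamma(4^n))\gtrsim n^{1/p-1/(2\kappa)}$.
\end{proposition}

\begin{proof}
Attach independent uniform signs $\xi_I$ to the dyadic subintervals of $\{1,\dots,2^n\}$ of lengths $1,2,\dots,2^{n-1}$. Put
\[
\theta=\frac{\eps_1}{2\sqrt n},\qquad y_t=X+\theta\sum_{I\ni t}\xi_IY,\qquad g_t=y_1\cdots y_t\qquad(1\le t\le2^n).
\]
Let $g_t=0$ for $t\le0$ and $g_t=g_{2^n}$ for $t>2^n$. The process $Z_t=(t,(\xi_I)_{\min I\le t})$ is a Markov chain, and $x_t=\lfloor g_t\rfloor$ is a function of $Z_t$. By \eqref{ballbox} and \eqref{quasi}, $d(x_{t-1},x_t)\lesssim1+|y_t|\lesssim\sqrt n$. So $x_t\in B_\Gamma(4^n)$ for large $n$, and Khintchine's inequality gives $\cE(d)\lesssim2^n$.

Fix $n/2\le k<n$ and $L=2^k\le t\le2^n$. The window $(t-L,t]$ contains a dyadic interval $I$ of length $L/2$. Let $g_t'$ and $x_t'$ be obtained by reversing the sign $\xi_I$. Since $\E|y_i-X|\le\eps_1/2$, the average of $|y_i-X|$ over the window is at most $\eps_1$ with probability at least $\frac12$. On that event, Lemma \ref{push} gives $N(g_t^{-1}g_t')\gtrsim L\theta^{1/\kappa}$. This quantity tends to infinity with $n$, so \eqref{quasi} shows that also $d(x_t,x_t')\gtrsim L\theta^{1/\kappa}$.

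Let $\tilde x_t$ be the image of $\tilde Z_t(t-L)$. Since $\min I>t-L$, the copy uses an independent sign on $I$. Hence $(x_t,\tilde x_t)$ and $(x_t',\tilde x_t)$ have the same law, and
\[
\E\, d(x_t,\tilde x_t)^p\ge2^{-p-1}\E\, d(x_t,x_t')^p\gtrsim L^pn^{-p/(2\kappa)}.
\]
Summing over $t$ and $k$ gives $\sum_k\cE_k(d)\gtrsim2^nn^{1-p/(2\kappa)}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{balls}]
In cases (G) and (L), Proposition \ref{upper} with $K\to\infty$ gives Markov $p$-convexity for $p\ge2\kappa$, and Proposition \ref{lower} excludes $p<2\kappa$. In particular, Euclidean spaces, and hence finite metric spaces, are Markov $p$-convex for $p\ge2$.

In case (L), let $p\ge2$ and let $f$ take values in $B_\Gamma(R)$. On this ball $d\le d^p\le(2R)^{p-1}d$. The triangle inequality along the last $2^k$ steps of the two paths therefore gives
\[
\cE_k(d)\le2(2R/2^k)^{p-1}\cE(d).
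\]
We use this for $k\ge K=\lceil\log2R\rceil$ and Proposition \ref{upper} for $k<K$, and obtain
\begin{equation}\label{refined}
\sum_{k\ge0}\cE_k(d)\lesssim(\log R)^{p\alpha}\cE(d_\pi)+\cE(d).
\end{equation}
This gives the upper bound in Theorem \ref{balls}. The lower bound is Proposition \ref{lower} when $\alpha>0$ and $R$ is large. Otherwise it holds because the ball contains two points.

A general infinite group $\Gamma'$ of polynomial growth has a torsion-free nilpotent subgroup $\Gamma$ of finite index \cite{gromov}. By Mal'cev's theorem, $\Gamma$ falls under case (L). If $\Phi$ is a set of coset representatives, then $(\gamma,\phi)\mapsto\gamma\phi$ is a biLipschitz bijection $\Gamma\times\Phi\to\Gamma'$. Markov convexity inequalities add over the factors of an $\ell_p$-product, and $\Phi$ is finite. So both theorems pass to $\Gamma'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
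Clearly $\kappa\le s$. If $\kappa\le2$, polarization shows that $[X,[Y,Z]]$ is alternating on $V_1$. The Jacobi identity then reads $3[X,[Y,Z]]=0$, so $s\le2$. Thus $3\le\kappa\le s$ when $s\ge3$.

To attain $\kappa=3$ we use a Grassmann envelope, a standard device in the theory of polynomial identities. Let $\Lambda$ be the exterior algebra on $e_1,\dots,e_s$, and let $\R\langle a,b\rangle$ be the free associative algebra on two letters. In the ordinary tensor product $\Lambda\otimes\R\langle a,b\rangle$, let $\g$ be the Lie algebra generated under commutators by
\[
V_1=\{\xi\otimes a+\zeta\otimes b:\ \xi,\zeta\in\Lambda^1\}.
\]
It is stratified by degree and has step at most $s$. In the expansion of
\[
[e_1\otimes a,[\dots,[e_{s-1}\otimes a,e_s\otimes b]\dots]],
\]
the only term whose word ends in $b$ is $e_1\cdots e_s\otimes a^{s-1}b\ne0$. So the step is exactly $s$. If $X=\xi\otimes a+\zeta\otimes b$, every term in the expansion of $\ad_X^3Y$ contains $\xi$ twice or $\zeta$ twice, and so vanishes. Hence $\kappa=3$.

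For $3\le j\le s$, take the product of this group with the free Carnot group of rank $2$ and step $j$. It has step $s$ and $\kappa=j$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonembedding}]
The lower bound follows from \eqref{obstruction} and Theorem \ref{balls}. For the upper bound we may assume case (L), since a finite factor $\Phi$ can be added to $M$. Give $B_\Gamma(R)$ the metric
\[
d_R=d_\pi+(\log R)^{-\alpha}d.
\]
The identity map from $d$ to $d_R$ has distortion $O((\log R)^\alpha)$. By \eqref{refined} and the Markov $p$-convexity of $V_1$,
\[
\sum_k\cE_k(d_R)\lesssim\cE(d_\pi)+(\log R)^{-p\alpha}\cE(d)\lesssim\cE(d_R),
\]
uniformly in $R$. Let $M$ be the $\ell_p$-sum of the spaces $(B_\Gamma(R),d_R)$, $R=2,3,\dots$, each based at the identity. Then $M$ is Markov $p$-convex and contains each of them isometrically.
\end{proof}

\section{Sharp distortion of Laakso graphs}\label{s:laakso}

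We use the graphs of \cite{li}. The graph $\cL_0$ is an edge. The graph $\cL_1$ is an $8$-cycle with a pendant edge at each of two antipodal vertices, called forks. Replacing every edge of $\cL_{n-1}$ by $\cL_1$ gives $\cL_n$. We regard edges as unit intervals and let the height $h$ be the distance from one of the two terminals. A \emph{$j$-cell} is a copy of $\cL_j$ in $\cL_n$ that arises from an edge of $\cL_{n-j}$. Its terminals differ in height by $6^j$.

Write $\HH_1=\mathbb C\times\R$, with product $(z,t)(z',t')=(z+z',t+t'+\frac12\im\bar zz')$. We use the Carnot--Carath\'eodory metric $d_{\HH}$, so that $d_{\HH}(0,(z,t))\asymp|z|+|t|^{1/2}$. Our map is Li's double diamond embedding, with one fixed slope in place of his decreasing sequence of angles.

Let $\theta=\theta_0/\sqrt n$, where $\theta_0$ is a small absolute constant, and let
\[
\sigma=(0,1,-1,-1,1,0).
\]
We assign a complex \emph{velocity} to every cell. The $n$-cell has velocity $1$. A $j$-cell of velocity $\zeta$, $j\ge1$, is crossed by two routes of six $(j-1)$-cells each. These receive the velocities $\zeta(1+i\theta\sigma_l)$, $1\le l\le6$, on one route and $\zeta(1-i\theta\sigma_l)$ on the other. All velocities satisfy $1\le|\zeta|\le(1+\theta^2)^{n/2}\le2$.

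The step function with values $\sigma$ has integral zero, and so does its primitive. Hence, on either route, the six elements $(6^{j-1}\zeta(1\pm i\theta\sigma_l),0)$ have product $(6^j\zeta,0)$. By downward induction on $j$ we can therefore define $f:\cL_n\to\HH_1$ so that its increment across each $j$-cell of velocity $\zeta$ is $(6^j\zeta,0)$. Edges go to horizontal segments, so $f$ is $2$-Lipschitz. Let $F=\pi\circ f$.

\begin{lemma}\label{series}
For vertices $x,y$, we have $|F(x)-F(y)|\ge|h(x)-h(y)|-C\theta d(x,y)$, with $C$ absolute.
\end{lemma}

\begin{proof}
Subdividing an $l$-cell moves its planar image by $O(\theta6^l)$. So if $x,x'$ lie in a $j$-cell of velocity $\zeta$, then
\[
F(x)-F(x')=(h(x)-h(x'))\zeta+O(\theta6^j).
\]
A subcell at a terminal of its parent has the velocity of its parent. Hence the velocities of two $j$-cells with a common terminal differ by at most $4\theta$. For $x\ne y$, choose $j$ with $6^{j-1}<d(x,y)\le6^j$. Then $x$ and $y$ lie in one $j$-cell or in two with a common terminal. The lemma follows because $|\zeta|\ge1$.
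\end{proof}

\begin{lemma}\label{parallel}
There is an absolute $c_1>0$ such that, for all small enough $\theta_0$, any points $x,y$ of equal height satisfy $d_{\HH}(f(x),f(y))\ge c_1\theta^{1/2}d(x,y)$.
\end{lemma}

\begin{proof}
Let $x\neq y$, and take a smallest cell containing both. They lie on its two different routes, between the forks. Let $o$ be a fork nearest to them in height, and let $r$ be the height difference. Then $d(x,y)\le2r$. Since $\sigma$ is a palindrome, the two forks play symmetric roles, and we may assume that $o$ is the lower one. After a translation, a rotation and a rescaling, which change distance ratios by a factor of at most $2$, we may also assume that $f(o)=0$, that the cell has velocity $1$, and that its ten subcells have length $1$. Thus $0<r\le2$.

Let $P:[0,r]\to\mathbb C$ be the image under $F$ of a geodesic from $o$ to $x$. Its derivative is a finite product
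\[
P'=\prod_{k\ge0}(1+i\theta v_k).
\]
Exchanging $x$ and $y$ if necessary, $v_0$ is $1$ on $(0,1)$ and $-1$ on $(1,2)$. For $k\ge1$, on each block $[6^{1-k}l,6^{1-k}(l+1)]$ the function $v_k$ runs through the values $\sigma$ or $-\sigma$ in six equal steps. Put
\[
y_k(\tau)=\int_0^\tau v_k,\qquad A_k=\int_0^ry_k,\qquad A=\sum_{k\ge0}A_k.
\]
Let $k_0$ be the least $k\ge1$ with $6^{-k}<r$. For $1\le k<k_0$, $v_k$ vanishes on $(0,r)$. Direct integration gives $A_0\ge r^2/4$. For $k\ge k_0$ it gives $|y_k|\le6^{-k}$ and
\[
|A_k|\le\min\{36^{-k},\tfrac12(r-6^{-k})^2\}\le r^2/5.
\]
Since $\sum_{k>k_0}36^{-k}\le r^2/35$, we conclude that
\begin{equation}\label{area}
A\ge\Big(\frac14-\frac15-\frac1{35}\Big)r^2\ge\frac{r^2}{50}.
\end{equation}

We now bound the nonlinear terms. The function $\zeta_k=\prod_{l<k}(1+i\theta v_l)$ is constant on each block of $v_k$, and $y_k$ vanishes at the ends of each block. Therefore $P(\tau)=\tau+i\theta\sum_k\zeta_k(\tau)y_k(\tau)$. On $[0,r]$ we have $\zeta_0=1$, and $|\zeta_k-1|\le2\theta(k-k_0+1)$ for $k\ge k_0$. It follows that
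\[
P(\tau)=\tau+i\theta\sum_ky_k(\tau)+E(\tau),\qquad|E|\lesssim\theta^2r,\qquad|\im P|\lesssim\theta r.
\]
Since $|P'|\le2$, integration by parts gives $\int_0^r\im P\,d(\re E)=O(\theta^2r^2)$. The vertical coordinate of $f(x)$ is thus
\[
\frac12\re P(r)\im P(r)-\int_0^r\im P\,d(\re P)=\frac r2\im P(r)-\theta A+O(\theta^2r^2).
\]
The same formula holds for $y$, with a path $\tilde P$ and a number $\tilde A$. There $v_0$ has the opposite sign, so $\tilde A\le-r^2/50$. Also
\[
\im\big(\overline{P(r)}\tilde P(r)\big)=r\big(\im\tilde P(r)-\im P(r)\big)+O(\theta^2r^2).
\]
Hence the vertical coordinate of $f(x)^{-1}f(y)$ is $\theta(A-\tilde A)+O(\theta^2r^2)$. By \eqref{area}, this is at least $\theta r^2/50$ when $\theta_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{laakso}]
Let $c=\min\{c_1/8,1/2\}$, and let $x,y$ be vertices. If $|h(x)-h(y)|\ge c\theta^{1/2}d(x,y)$, then Lemma \ref{series} gives $d_{\HH}(f(x),f(y))\gtrsim\theta^{1/2}d(x,y)$, provided $\theta_0$ is small.

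Otherwise, move $y$ along a geodesic between the terminals to a point $y'$ of height $h(x)$. Then $d(y,y')\le c\theta^{1/2}d(x,y)$ and $d(x,y')\ge d(x,y)/2$. Lemma \ref{parallel} and the Lipschitz bound give
\[
d_{\HH}(f(x),f(y))\ge\Big(\frac{c_1}2-2c\Big)\theta^{1/2}d(x,y)\ge\frac{c_1}4\theta^{1/2}d(x,y).
\]
So $f$ has distortion $O(\theta^{-1/2})=O(n^{1/4})$.

Conversely, the directed random walk on $\cL_n$ shows that $\Pi_p(\cL_n)\gtrsim n^{1/p}$; see the proofs of Corollaries 1.3 and 1.4 in \cite{li}, which follow \cite[Proposition 3.1]{MN}. Since $\HH_1$ is Markov $4$-convex, \eqref{obstruction} gives the matching lower bound.
\end{proof}

\end{document}
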